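\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\renewcommand{\emptyset}{\varnothing}
\renewcommand{\theta}{\vartheta}
\newcommand{\ceq}{\coloneqq}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\pcsp}{\operatorname{PCSP}}
\newcommand{\fpc}{\ensuremath{\mathrm{FPC}}}
\newcommand{\clog}[1]{\mathrm{C}^{#1}_{\infty\omega}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}

\begin{document}

\title[On Approximate Graph Homomorphism]{On Approximate Graph Homomorphism in Counting Logics and the Sum-of-Squares Hierarchy}
\author{Claude}
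\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that counting logic with finitely many variables cannot separate the graphs that map homomorphically to a given odd cycle from the graphs of large chromatic number.
Consequently, a promise homomorphism problem between two graphs is solvable in fixed-point logic with counting only if the first graph is bipartite or the second has a loop.
This is an unconditional counterpart, in descriptive complexity, of the conjecture of Brakensiek and Guruswami.
The same lower bound holds for every level of the sum-of-squares hierarchy.
On $N$ vertices the chromatic number can be as large as $\Omega(\log N/\log\log N)$, even against polylogarithmically many variables or levels.
The proof attaches parity constraints to the vertices of a Schrijver graph and shows that twisting these constraints lowers the chromatic number to three.
\end{abstract}

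\maketitle

\section{Introduction}

Descriptive complexity can prove lower bounds for whole families of algorithms without any complexity theoretical assumption.
A central tool is fixed-point logic with counting, \fpc, which is strong enough to express linear programming \cite{ADH15} and the levels of the Lasserre hierarchy for constraint problems \cite{DW17}, while its limits can be analysed by games \cite{CFI92,Hel96}.
In this paper we study these limits for \emph{approximate graph homomorphism}.
For fixed graphs $G$ and $H$ with a homomorphism $G\to H$, the promise problem $\pcsp(G,H)$ asks to tell the graphs that map to $G$ from those that do not even map to $H$.
For two cliques this is approximate graph colouring.
Brakensiek and Guruswami conjectured that the problem is NP-hard unless $G$ is bipartite or $H$ has a loop \cite{BG21}, extending the theorem of Hell and Ne\v{s}et\v{r}il for $G=H$ \cite{HN90}.
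It suffices to treat the case where $G$ is a long odd cycle and $H$ a large clique.
Hardness has been shown, for instance, for $(K_3,K_5)$ \cite{BBKO21}, for odd cycles against $K_3$ \cite{KOWZ23} and $K_4$ \cite{AFOTW25}, and for all pairs under a variant of the Rich 2-to-1 Games Conjecture \cite{BKLM21}.

A parallel line of work asks whether the known algorithmic methods provably fail on these problems.
Approximate colouring is not solved by local consistency \cite{AD22}, by linear programming hierarchies combined with integer linear equations \cite{CZ23,CN25}, or by cohomological consistency \cite{CGP26}.
For approximate graph homomorphism, Ciardo and \v{Z}ivn\'y ruled out local consistency \cite{CZ24b} and the basic semidefinite relaxation combined with integer linear equations \cite{CZ24a}.
Semidefinite gaps for colouring are polynomially large for the basic relaxation \cite{FLS04}, and Tulsiani obtained gaps at higher levels when $G$ is a large clique \cite{Tul09}.
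The work closest to ours is by Dawar and Moln\'ar, who proved that \fpc{} cannot separate the 3-colourable graphs from those that are not $c$-colourable, for any constant $c$ \cite{DM25}.
Their proof rests on a definable version of the 2-to-2 Games Theorem \cite{KMS23}.
These results leave open whether \fpc, or a fixed level of the sum-of-squares hierarchy, solves some non-trivial case of approximate graph homomorphism.

We answer both questions negatively.
For all $g,k,n\ge1$ we construct two graphs with at most $(cgkn)^n$ vertices, where $c$ is an absolute constant, that satisfy the same sentences of $k$-variable counting logic.
One of them maps to the cycle $C_{2g+1}$ and the other has chromatic number $n+2$ (Theorem~\ref{thm:main}).
This determines all promise homomorphism problems for graphs that are solvable in \fpc, and it turns out that Datalog already solves them (Theorem~\ref{thm:dichotomy}).
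Moreover, level $d$ of the sum-of-squares hierarchy fails to refute that a Schrijver graph with chromatic number $n+2$ and at most $(cgdn)^n$ vertices maps to $C_{2g+1}$ (Theorem~\ref{thm:sos}).
The bounds allow the chromatic number to grow almost logarithmically in the size of the graphs, so they strengthen the theorem of Dawar and Moln\'ar also for 3-colourability.

No probabilistically checkable proofs are used.
As in the construction of Cai, F\"urer and Immerman \cite{CFI92}, our two graphs consist of local solutions to a satisfiable and to an unsatisfiable system of parity constraints.
The roles of the two systems, however, are the reverse of those in a reduction.
The satisfiable system gives the graph with \emph{large} chromatic number, since a solution embeds a Schrijver graph into it.
For the unsatisfiable system every assignment violates an odd number of constraints, and the main new step is a formula that turns this fact into a homomorphism to an odd cycle.

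Section~\ref{sec:graphs} introduces the two graphs and Section~\ref{sec:phase} constructs the homomorphism.
Section~\ref{sec:logic} deals with counting logic and Section~\ref{sec:sos} with the sum-of-squares hierarchy.
These two sections can be read independently of each other.

\section{Preliminaries}

We assume some familiarity with finite variable logics and refer to \cite{Ott97} for background.
Logarithms are to base two.

\subsection*{Graphs}

All graphs are finite, undirected and non-empty.
We write $G\to H$ if there is a homomorphism from $G$ to $H$, and $\chi(G)$ for the chromatic number.
The cycle $C_{2g+1}$ is presented on the vertex set $\bZ_{2g+1}$ with $i$ adjacent to $i+g$ and $i+g+1$.
This is a single cycle because $g+1\equiv-g$ and $g$ is coprime to $2g+1$.

Let $G\to H$, where loops are allowed.
A class of graphs \emph{solves} $\pcsp(G,H)$ if it contains every graph that does not map to $H$ and no graph that maps to $G$.
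The problem is solvable in a logic if some class definable in that logic solves it.

\subsection*{Logic}

By $\clog{k}$ we denote infinitary logic with counting quantifiers and $k$ variables, and $\clog{\omega}$ is the union of these logics.
On finite structures Datalog is contained in \fpc, which is contained in $\clog{\omega}$ \cite{Ott97}.
We write $G\equiv_kG'$ if $G$ and $G'$ satisfy the same sentences of $\clog{k}$.
For $k\ge2$ this means that the $(k-1)$-dimensional Weisfeiler--Leman algorithm does not distinguish them \cite{CFI92}.

The \emph{bijective $k$-pebble game} on $G$ and $G'$ uses $k$ pairs of pebbles, which are initially off the board.
In each round Spoiler lifts a pair, Duplicator chooses a bijection $f\colon V(G)\to V(G')$, and Spoiler places the pair on some vertex $u$ and on $f(u)$.
Duplicator wins if after every round the pebbled pairs form a partial isomorphism.

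\begin{thm}[\cite{Hel96}]\label{thm:hella}
Duplicator wins the bijective $k$-pebble game on $G$ and $G'$ if and only if $G\equiv_kG'$.
\end{thm}

\subsection*{Schrijver Graphs}

Let $r,n\ge1$ and arrange the \emph{positions} $1,\dots,2r+n$ on a cycle.
A \emph{stable set} is a set of exactly $r$ positions, no two of which are cyclically consecutive.
The vertices of the \emph{Schrijver graph} $S(r,n)$ are the stable sets, and two of them are adjacent if they are disjoint.
The number of vertices is
\begin{equation}\label{eq:size}
\frac{2r+n}{r+n}\binom{r+n}{n}\le2\Big(\frac{e(r+n)}{n}\Big)^n.
\end{equation}
We need Schrijver's strengthening of Lov\'asz's theorem on Kneser graphs \cite{Lov78}.

\begin{thm}[\cite{Sch78}]\label{thm:schrijver}
$\chi(S(r,n))=n+2$.
\end{thm}

\subsection*{Parity Constraints}

Let $\Gamma=(V,E)$ be a connected graph with $V=\{1,\dots,m\}$.
Sets of edges and sets of vertices are viewed as vectors over $\bF_2$, so $+$ denotes symmetric difference.
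For $z\subseteq E$ let $\partial z$ be the set of vertices incident with an odd number of edges in $z$.
The map $\partial$ is linear, $|\partial z|$ is always even, and the edge set of a path from $u$ to $v$ is mapped to $\{u\}+\{v\}$.
The \emph{defect} of $z$ is
\[D(z)\ceq\partial z+\{1\}.\]
It is the set of constraints that $z$ violates in the unsatisfiable Tseitin system $\partial z=\{1\}$, and its size is always odd.

\begin{defi}
The graph $\Gamma$ is \emph{$t$-robust} if it is connected and 3-regular, and for every $U\subseteq V$ with $|U|\le t$ the graph $\Gamma-U$ has a component with more than $m/2$ vertices.
This component is denoted by $K(U)$.
\end{defi}

\noindent
The component $K(U)$ is unique, and $U\subseteq U'$ implies $K(U')\subseteq K(U)$.

\begin{lem}\label{lem:robust}
There is a constant $c_0$ such that for every $t\ge1$ some $t$-robust graph has at most $c_0t$ vertices.
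\end{lem}

\begin{proof}
There is an $\eta>0$ such that for every sufficiently large even $m$ there is a 3-regular graph on $m$ vertices in which at least $\eta|W|$ edges leave every set $W$ of at most $m/2$ vertices \cite{Bol88}.
Such a graph is connected.
Take the least admissible $m$ with $m\ge4t$ and $m>12t/\eta$.
Suppose that $|U|\le t$ and that all components of $\Gamma-U$ have at most $m/2$ vertices.
Then some union $W$ of components satisfies $m/4\le|W|\le m/2$: either a single component does, or all are smaller than $m/4$ and we add them one at a time.
Every edge leaving $W$ ends in $U$, so $\eta m/4\le3t$, a contradiction.
\end{proof}

\section{Twisted Schrijver Graphs}\label{sec:graphs}

If $r$ is much larger than $n$, a stable set consists of a few long stretches on which it contains precisely the even or precisely the odd positions.
We cut the positions into blocks, one for each vertex of a robust graph, and let a stable set carry a solution of the parity constraints at those few blocks in which it switches between the two patterns.

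Throughout this and the next section, fix $g,n\ge1$ and a connected 3-regular graph $\Gamma=(V,E)$ with $V=\{1,\dots,m\}$.
Put
\[q\ceq3n(2g+1)\]
and let $r$ be any number with $2r+n\ge mq$.
The \emph{block} of $v\in V$ consists of the $q$ positions $(v-1)q+1,\dots,vq$.
A stable set $A$ \emph{matches} a position $i$ if either $i$ is even and $i\in A$, or $i$ is odd and $i\notin A$.

\begin{defi}
For a stable set $A$ let $a_v(A)\in\{0,\dots,q\}$ be the number of positions in the block of $v$ that $A$ matches.
The set of \emph{mixed} vertices is $M(A)\ceq\{v\in V:0<a_v(A)<q\}$, and $E(A)$ is the set of edges of $\Gamma$ with at least one end in $M(A)$.
\end{defi}

\begin{lem}\label{lem:blocks}
Let $A$ and $B$ be stable sets.
\begin{enumerate}
\item $|M(A)|\le n$ and $|E(A)|\le3n$.
\item If $A\cap B=\emptyset$, then $\sum_{v\in V}|a_v(A)+a_v(B)-q|\le n$.
\end{enumerate}
\end{lem}

\begin{proof}
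There are $2r+n$ pairs of cyclically consecutive positions.
Every element of $A$ lies in two of them and no pair contains two elements of $A$, so exactly $n$ pairs avoid $A$.
The block of a mixed vertex contains consecutive positions of which $A$ matches exactly one.
As their parities differ, either both or none of them belong to $A$, and stability excludes the first case.
Since the blocks are disjoint, we obtain $|M(A)|\le n$, and $|E(A)|\le3n$ follows from 3-regularity.

For the second item, note that exactly $n$ positions lie outside $A\cup B$.
Every other position belongs to exactly one of the two sets and is therefore matched by exactly one of them.
So $|a_v(A)+a_v(B)-q|$ is at most the number of positions in the block of $v$ that lie outside $A\cup B$.
\end{proof}

\begin{defi}\label{def:graphs}
The vertices of the \emph{untwisted graph} $S^0$ are the pairs $(A,x)$, where $A$ is a stable set, $x\subseteq E(A)$ and $\partial x\cap M(A)=\emptyset$.
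The vertices of the \emph{twisted graph} $S^1$ are the pairs $(A,x)$, where $A$ is a stable set, $x\subseteq E(A)$ and $D(x)\cap M(A)=\emptyset$.
In both graphs, $(A,x)$ and $(B,y)$ are adjacent if
\[A\cap B=\emptyset\quad\text{and}\quad x\cap E(B)=y\cap E(A).\]
\end{defi}

\noindent
The last equation says that $x$ and $y$ agree on $E(A)\cap E(B)$.
Since $E(A)$ contains all edges at the vertices of $M(A)$, for every $z\subseteq E$ we have
\begin{equation}\label{eq:restrict}
(A,z\cap E(A))\text{ is a vertex of }S^1\iff D(z)\cap M(A)=\emptyset.
\end{equation}

\begin{prop}\label{prop:untwisted}
$\chi(S^0)=n+2$.
\end{prop}

\begin{proof}
The maps $A\mapsto(A,\emptyset)$ and $(A,x)\mapsto A$ are homomorphisms between $S(r,n)$ and $S^0$.
Now apply Theorem~\ref{thm:schrijver}.
\end{proof}

\section{Mapping the Twisted Graph to an Odd Cycle}\label{sec:phase}

In this section we place the vertices of $S^1$ on the circle $\bZ_{2q}$ such that adjacent vertices are almost opposite.
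When we pass from a stable set to a disjoint one, each number $a_v$ is approximately replaced by $q-a_v$.
This leaves the distances $|a_u-a_v|$ almost unchanged, while a value $a_v\in\{0,q\}$ moves half way around the circle.
We therefore add up an odd number of such values, namely those at the defect, and use the distances to make the result independent of where the defect lies.

\begin{defi}
The \emph{phase} of a stable set $A$ and a set $z\subseteq E$ is
\[\theta(A,z)\ceq\sum_{uv\in z}|a_u(A)-a_v(A)|+\sum_{v\in D(z)}a_v(A)\ \in\bZ_{2q}.\]
\end{defi}

\begin{lem}\label{lem:local}
For every stable set $A$ and every $z\subseteq E$ we have $\theta(A,z)=\theta(A,z\cap E(A))$.
\end{lem}

\begin{proof}
It suffices to show that the phase is unchanged when a single edge $uv\notin E(A)$ is added to or removed from $z$.
This operation replaces $D(z)$ by $D(z)+\{u,v\}$.
Writing $a_u,a_v$ for $a_u(A),a_v(A)$, it changes the phase by
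\[\pm|a_u-a_v|\pm a_u\pm a_v\]
for some choice of signs.
Neither $u$ nor $v$ is mixed, so the numbers $|a_u-a_v|$, $a_u$ and $a_v$ lie in $\{0,q\}$ and the signs are irrelevant modulo $2q$.
Finally, $|a_u-a_v|+a_u+a_v=2\max(a_u,a_v)\equiv0\pmod{2q}$.
\end{proof}

\begin{lem}\label{lem:opposite}
If $(A,x)$ and $(B,y)$ are adjacent in $S^1$, then there is an integer $\delta$ with $|\delta|\le3n$ and
\[\theta(B,y)-\theta(A,x)\equiv q+\delta\pmod{2q}.\]
\end{lem}

\begin{proof}
Let $z\ceq x\cup y$.
By adjacency, $z\cap E(A)=x$ and $z\cap E(B)=y$.
Lemma~\ref{lem:local} thus allows us to compare $\theta(B,z)$ with $\theta(A,z)$.
Put $\varepsilon_v\ceq a_v(A)+a_v(B)-q$, so that $\sum_v|\varepsilon_v|\le n$ by Lemma~\ref{lem:blocks}.

For every edge $uv$ we have
\[a_u(B)-a_v(B)=-\big(a_u(A)-a_v(A)\big)+\varepsilon_u-\varepsilon_v.\]
Hence the first sums in the two phases differ by an integer $\delta$ with
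\[|\delta|\le\sum_{uv\in z}\big(|\varepsilon_u|+|\varepsilon_v|\big)\le3\sum_{v\in V}|\varepsilon_v|\le3n.\]

Now let $v\in D(z)$.
By \eqref{eq:restrict}, the vertex $v$ is mixed neither for $A$ nor for $B$, so $a_v(A)$ and $a_v(B)$ lie in $\{0,q\}$.
They cannot be equal, as this would give $|\varepsilon_v|=q>n$.
Thus $a_v(B)-a_v(A)\equiv q\pmod{2q}$, and the second sums differ by $q\,|D(z)|$ modulo $2q$.
Because $|D(z)|$ is odd, this is congruent to $q$.
\end{proof}

\noindent
Notice that the twist enters only in the last sentence of this proof.
For the untwisted graph the same formula, with $\partial z$ in place of $D(z)$, gives almost equal phases to adjacent vertices.

\begin{thm}\label{thm:twisted}
$S^1\to C_{2g+1}$.
\end{thm}

\begin{proof}
Since $2q=6n(2g+1)$, the map
\[h(A,x)\ceq\Big\lfloor\frac{\theta(A,x)}{6n}\Big\rfloor\in\bZ_{2g+1}\]
does not depend on the integer chosen to represent the phase.
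By Lemma~\ref{lem:opposite}, the phases of adjacent vertices have representatives whose difference lies between $q-3n=6ng$ and $q+3n=6n(g+1)$.
So their images under $h$ differ by $g$ or by $g+1$.
\end{proof}

\section{Characterising the Definable Promise Problems}\label{sec:logic}

We have seen that $S^0$ and $S^1$ have very different chromatic numbers.
We now show that counting logic cannot tell them apart if $\Gamma$ is sufficiently robust.
Duplicator follows the usual strategy for structures built from parity constraints \cite{CFI92,DR07,ABD09}: she keeps the single violated constraint away from the pebbles.

\begin{prop}\label{prop:game}
If $\Gamma$ is $kn$-robust, then $S^0\equiv_kS^1$.
\end{prop}

\begin{proof}
We describe a winning strategy for Duplicator in the bijective $k$-pebble game.
In a given position let $U$ be the union of the sets $M(A)$ over all pebbled vertices $(A,x)$ of $S^0$.
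By Lemma~\ref{lem:blocks} we have $|U|\le kn$.
Duplicator maintains a set $z\subseteq E$ with the following properties.
\begin{enumerate}
\item $D(z)=\{v\}$ for some $v\in K(U)$.
\item Every pebbled vertex $(A,x)$ of $S^0$ is paired with $\big(A,x+(z\cap E(A))\big)$.
\end{enumerate}
At the start $K(\emptyset)=V$, and $z=\emptyset$ works.
Property (2) guarantees that the pebbled pairs form a partial isomorphism.
Indeed, for pebbled vertices $(A,x)$ and $(B,y)$ the sets $x\cap E(B)$ and $y\cap E(A)$ are both changed by adding $z\cap E(A)\cap E(B)$.
So equality and adjacency are preserved in both directions.

Suppose that Spoiler has lifted a pair of pebbles, and let $U$ refer to the remaining ones.
The set $K(U)$ has not become smaller, so both properties still hold, and now $|U|\le(k-1)n$.
For every stable set $A$, Duplicator chooses a vertex
\[v_A\in K(U\cup M(A))\subseteq K(U)\]
and the edge set $p_A$ of a path from $v$ to $v_A$ inside $K(U)$.
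The set $z_A\ceq z+p_A$ has defect $\{v_A\}$.
She plays the map
\[f(A,x)\ceq\big(A,x+(z_A\cap E(A))\big).\]
For $x\subseteq E(A)$ we have $D(x+z_A)=\partial x+\{v_A\}$, and $v_A\notin M(A)$.
By \eqref{eq:restrict}, the pair $f(A,x)$ is therefore a vertex of $S^1$ if and only if $(A,x)$ is a vertex of $S^0$.
Hence $f$ is a bijection from $S^0$ to $S^1$.

If Spoiler places the pebbles on $(A,x)$ and $f(A,x)$, Duplicator replaces $z$ by $z_A$.
Property (1) holds by the choice of $v_A$, and property (2) holds for the new pair.
It also holds for every other pebbled vertex $(B,y)$, because $p_A$ avoids $U\supseteq M(B)$ and thus contains no edge of $E(B)$.
Theorem~\ref{thm:hella} completes the proof.
\end{proof}

The main theorem combines the three properties of our graphs.

\begin{thm}\label{thm:main}
There is a constant $c$ such that for all $g,k,n\ge1$ there are loopless graphs $S^0$ and $S^1$ with at most $(cgkn)^n$ vertices and
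\[S^0\equiv_kS^1,\qquad\chi(S^0)=n+2,\qquad S^1\to C_{2g+1}.\]
\end{thm}

\begin{proof}
By Lemma~\ref{lem:robust} there is a $kn$-robust graph $\Gamma$ with $m\le c_0kn$ vertices.
Let $r$ be least with $2r+n\ge mq$, and take the graphs from Definition~\ref{def:graphs}.
The three properties are Propositions~\ref{prop:game} and~\ref{prop:untwisted} and Theorem~\ref{thm:twisted}.
We have $r+n\le mq=3n(2g+1)m$, and every stable set gives rise to at most $2^{3n}$ vertices.
By \eqref{eq:size}, each graph has at most $2\big(24e(2g+1)c_0kn\big)^n$ vertices.
\end{proof}

\noindent
We may assume $c\ge2$.
Adding the same number of isolated vertices to both graphs preserves all three properties, so the size can be prescribed.

\begin{cor}\label{cor:growing}
Let $g,k\ge1$ and $N\ge2$ satisfy $N\ge cgk\log N$.
There are graphs $G\equiv_kG'$ on $N$ vertices with $G\to C_{2g+1}$ and
\[\chi(G')>\frac{\log N}{\log(cgk\log N)}.\]
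\end{cor}

\begin{proof}
Let $n$ be the integer part of the right-hand side.
Then $1\le n\le\log N$, and hence $(cgkn)^n\le(cgk\log N)^n\le N$.
\end{proof}

\noindent
If $g$ and $k$ are polylogarithmic in $N$, the chromatic number is thus $\Omega(\log N/\log\log N)$.
If $g$ and $k$ are $N^{o(1)}$, it still tends to infinity.
For fixed graphs we obtain the announced classification.

\begin{thm}\label{thm:dichotomy}
Let $G\to H$ be graphs, possibly with loops.
The following are equivalent.
\begin{enumerate}
\item $G$ is bipartite or $H$ has a loop.
\item $\pcsp(G,H)$ is solvable in Datalog.
\item $\pcsp(G,H)$ is solvable in \fpc.
\item $\pcsp(G,H)$ is solvable in $\clog{\omega}$.
\end{enumerate}
If these conditions fail, then a sentence of $\clog{k}$ that solves the problem on all graphs with $N$ vertices must have $k=\Omega\big(N^{1/(\chi(H)-1)}\big)$.
\end{thm}

\begin{proof}
Assume (1).
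If $H$ has a loop, then every graph maps to $H$ and the empty class solves the problem.
If $G$ has no edges, the class of graphs with at least one edge solves it.
If $G$ is bipartite and has an edge, then $G\to K_2\to H$, and the class of graphs with a closed walk of odd length solves it.
All three classes are definable in Datalog, which gives (2).
The implications from (2) to (3) and from (3) to (4) are inclusions between the logics.

Now suppose that (1) fails.
Then $G$ has an odd cycle, so $C_{2g+1}\to G$ for some $g\ge1$, and $H$ has a finite chromatic number $\chi(H)\ge3$.
Apply Theorem~\ref{thm:main} with $n\ceq\chi(H)-1$ and an arbitrary $k$.
The graph $S^1$ maps to $G$, whereas $S^0$ does not map to $H$ because $\chi(S^0)>\chi(H)$.
Since $S^0\equiv_kS^1$, no sentence of $\clog{k}$ solves the problem, so (4) fails.
After adding isolated vertices, such a pair exists on $N$ vertices whenever $k\le N^{1/n}/(cgn)$.
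\end{proof}

\section{The Sum-of-Squares Hierarchy}\label{sec:sos}

We turn to semidefinite programming.
Here the hard instances are the Schrijver graphs themselves, and the twisted graph serves to construct a feasible solution of the relaxation.

A real function on a product set is a \emph{$j$-junta} if it depends on at most $j$ coordinates.
For graphs $F$ and $G$ let $J_j$ be the linear span of the $j$-juntas on the set of all maps $\varphi\colon V(F)\to V(G)$.

\begin{defi}\label{def:pseudo}
A \emph{pseudo-homomorphism of level $d$} from $F$ to $G$ is a linear map $\pE\colon J_{2d}\to\bR$ with the following properties.
\begin{enumerate}
\item $\pE[1]=1$.
\item $\pE[f^2]\ge0$ for all $f\in J_d$.
\item Let $X\subseteq V(F)$ with $|X|\le2d$. If $f(\varphi)$ depends only on the restriction of $\varphi$ to $X$, and vanishes whenever this restriction is a homomorphism from the induced subgraph $F[X]$ to $G$, then $\pE[f]=0$.
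\end{enumerate}
\end{defi}

\noindent
Such a map is a feasible solution at level $d$ of the sum-of-squares, or Lasserre, hierarchy.
In particular, it shows that the statement $F\to G$, written with the usual indicator variables, has no sum-of-squares refutation of degree $2d$.

The next lemma is the lower bound for Tseitin systems due to Grigoriev \cite{Gri01}; see also Schoenebeck \cite{Sch08}.
We include a proof of the version we need.
Subsets of $E$ are regarded as points of $\bF_2^E$.

\begin{lem}\label{lem:tseitin}
Let $\Gamma$ be $t$-robust.
There is a linear functional $L$ on the span of the $t$-juntas on $\bF_2^E$ with the following properties.
\begin{enumerate}
\item If $f$ depends only on a set $R$ of at most $t$ edges, then there is a vertex $v$, incident with some edge outside $R$, such that $L[f]$ is the average of $f$ over $\{z:D(z)=\{v\}\}$.
\item $L[f^2]\ge0$ for every $f$ in the span of the $\lfloor t/3\rfloor$-juntas.
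\end{enumerate}
\end{lem}

\begin{proof}
As $\Gamma$ is connected, each set $Z_v\ceq\{z:D(z)=\{v\}\}$ is non-empty, and hence a coset of $\ker\partial$.
Let $R\subseteq E$ with $|R|\le t$.
Robustness, applied to a set containing one end of each edge in $R$, shows that $(V,E\setminus R)$ has a component $K_R$ with more than $m/2$ vertices.
Each vertex of $K_R$ is incident with an edge outside $R$, and $T\subseteq R$ implies $K_R\subseteq K_T$.
For $u,v\in K_R$, adding a path from $u$ to $v$ that avoids $R$ is a bijection from $Z_u$ to $Z_v$ that preserves $z\cap R$.
So a function depending only on $R$ has the same average over $Z_v$ for all $v\in K_R$.

The characters $\psi_T(z)\ceq(-1)^{|T\cap z|}$ with $|T|\le t$ form a basis of the span of the $t$-juntas.
Define $L[\psi_T]$ as the average of $\psi_T$ over $Z_v$ for any $v\in K_T$.
A function depending only on $R$ is a linear combination of characters $\psi_T$ with $T\subseteq R$, so (1) holds with any $v\in K_R$.

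For (2), call two sets $T,T'$ of at most $t/3$ edges equivalent if $T+T'$ is orthogonal to $\ker\partial$.
If they are not equivalent, then $\psi_T\psi_{T'}$ has average zero on every coset of $\ker\partial$, and $L[\psi_T\psi_{T'}]=0$.
Fix a representative $T_0$ of an equivalence class and put $s_T\ceq L[\psi_T\psi_{T_0}]$ for the members $T$ of this class.
Given two members $T$ and $T'$, choose $v\in K_{T\cup T'\cup T_0}$.
On $Z_v$ the functions $\psi_T\psi_{T_0}$ and $\psi_{T'}\psi_{T_0}$ are constant, with values $s_T$ and $s_{T'}$.
Their product is $\psi_T\psi_{T'}$, so $L[\psi_T\psi_{T'}]=s_Ts_{T'}$.
For $f=\sum_T\lambda_T\psi_T$ we conclude that
\[L[f^2]=\sum_{\mathcal C}\Big(\sum_{T\in\mathcal C}\lambda_Ts_T\Big)^2\ge0,\]
where $\mathcal C$ ranges over the equivalence classes.
\end{proof}

\begin{thm}\label{thm:sos}
There is a constant $c_1$ such that for all $g,d,n\ge1$ and all $r\ge c_1gdn^2$ there is a pseudo-homomorphism of level $d$ from $S(r,n)$ to $C_{2g+1}$.
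For the least such $r$, the graph $S(r,n)$ has chromatic number $n+2$ and at most $(cgdn)^n$ vertices, where $c$ is an absolute constant.
\end{thm}

\begin{proof}
Let $t\ceq9nd$ and let $\Gamma$ be a $t$-robust graph with $m\le c_0t$ vertices.
Then $mq\le81c_0gdn^2$, so for $c_1\ceq81c_0$ we have $2r+n\ge mq$ and the twisted graph $S^1$ is defined.
Let $h\colon S^1\to C_{2g+1}$ be the homomorphism from Theorem~\ref{thm:twisted}.
Every $z\subseteq E$ determines a map $\varphi_z$ from the stable sets to $\bZ_{2g+1}$, namely
\[\varphi_z(A)\ceq\begin{cases}h(A,z\cap E(A))&\text{if }(A,z\cap E(A))\text{ is a vertex of }S^1,\\0&\text{otherwise.}\end{cases}\]
The value $\varphi_z(A)$ depends only on the at most $3n$ coordinates of $z$ in $E(A)$.
Hence, for $f\in J_j$, the function $f^*(z)\ceq f(\varphi_z)$ lies in the span of the $3nj$-juntas.
With $L$ from Lemma~\ref{lem:tseitin} we may therefore define
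\[\pE[f]\ceq L[f^*]\qquad\text{for }f\in J_{2d}.\]
Clearly $\pE[1]=1$.
If $f\in J_d$, then $f^*$ lies in the span of the $(t/3)$-juntas and $\pE[f^2]=L[(f^*)^2]\ge0$.

Let $X$ and $f$ be as in the third condition of Definition~\ref{def:pseudo}.
Then $f^*$ depends only on $R\ceq\bigcup_{A\in X}E(A)$, and $|R|\le6nd\le t$.
So $\pE[f]$ is an average of values $f(\varphi_z)$ with $D(z)=\{v\}$, where $v$ is incident with an edge outside $R$.
Such a vertex $v$ is not mixed for any $A\in X$.
By \eqref{eq:restrict}, all pairs $(A,z\cap E(A))$ with $A\in X$ are vertices of $S^1$.
They are restrictions of the same set $z$, so disjoint members of $X$ yield adjacent vertices.
Thus $\varphi_z$ is a homomorphism on the subgraph induced by $X$, and $f(\varphi_z)=0$.
This proves $\pE[f]=0$.

The last claim follows from Theorem~\ref{thm:schrijver} and \eqref{eq:size}.
\end{proof}

\begin{cor}
Let $G\to H$, where $G$ is not bipartite and $H$ has no loop.
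For every $d$ there is a graph with $O(d^{\chi(H)-1})$ vertices that does not map to $H$ but has a pseudo-homomorphism of level $d$ to $G$.
In particular, no fixed level of the sum-of-squares hierarchy solves $\pcsp(G,H)$.
\end{cor}

\begin{proof}
Choose $g$ and a homomorphism $\iota\colon C_{2g+1}\to G$, and apply Theorem~\ref{thm:sos} with $n\ceq\chi(H)-1$.
If $\pE$ is the resulting pseudo-homomorphism, then $f\mapsto\pE[\varphi\mapsto f(\iota\circ\varphi)]$ is a pseudo-homomorphism of level $d$ to $G$.
\end{proof}

\noindent
The calculation from Corollary~\ref{cor:growing} applies here as well.
For polylogarithmic $d$, level $d$ fails to refute the 3-colourability of a graph with at most $N$ vertices and chromatic number $\Omega(\log N/\log\log N)$.

\section{Concluding Remarks}

For promise homomorphism problems between graphs, adding counting and arbitrary fixed points to Datalog brings no gain, and the boundary of definability is the one that Brakensiek and Guruswami proposed for polynomial time.
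The only topological input to the proof is Schrijver's theorem.
Theorem~\ref{thm:sos} can also be read as a statement about that theorem: for fixed $n\ge2$, even its weak consequence that $S(r,n)$ is not 3-colourable requires sum-of-squares proofs of degree $\Omega(r)$.

Let us point out two limits of the method.
For fixed $G$ and $H$ our lower bounds on the number of variables and on the level are polynomial in the size of the instance, with an exponent that depends on $H$.
We do not obtain linear bounds.
Furthermore, the twist in our graphs is a system of linear equations over $\bF_2$.
The argument therefore gives no lower bound for logics with linear-algebraic operators, or for hierarchies that combine sum-of-squares with integer linear equations.

\end{document}
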